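\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Esp}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathsf g}
\newcommand{\F}{\mathsf F}
\newcommand{\K}{\mathsf K}
\newcommand{\CC}{\mathsf C}
\newcommand{\bN}{\mathbf N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bq}{\mathbf q}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\RN}{\mathcal R_N}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\indic}{\mathbf 1}
\newcommand{\Fluct}{\mathrm{Fluct}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\adj}{adj}
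\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Coulomb gases with a disconnected droplet]{Discrete Gaussian Fluctuations for Two-Dimensional Coulomb Gases with a Disconnected Droplet at Any Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuations of the two-dimensional Coulomb gas in the multi-cut regime, for every inverse temperature $\beta>0$ and every regular droplet. The numbers of particles in the components of the droplet asymptotically follow a discrete Gaussian law, whose quadratic form is $\beta$ times the inverse of the capacitance matrix. Every smooth linear statistic is asymptotically the sum of a linear function of these numbers and of an independent Gaussian, and its Laplace transform is given by a ratio of theta functions. The proof extends the transport method and Serfaty's ``H\"older trick'' to an integer parameter, the number of particles moved from one component to another.
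\end{abstract}
\maketitle

\noindent{\bf keywords:} Coulomb gas, multi-cut regime, filling fractions, discrete Gaussian, theta function, transport.

\section{Introduction}

\subsection{Setting of the problem}
We study the two-dimensional Coulomb gas at inverse temperature $\beta>0$, that is, the probability measure
\begin{equation}\label{gibbs}
d\PP_{N,\beta}(X)=\frac1{Z^V_{N,\beta}}e^{-\beta\mathcal H_N(X)}dX,\qquad
\mathcal H_N(X)=\frac12\sum_{i\ne j}\g(x_i-x_j)+N\sum_{i=1}^NV(x_i),
\end{equation}
where $X=(x_1,\dots,x_N)\in(\R^2)^N$ and $\g(x)=-\log|x|$. For $\beta=2$ it is the eigenvalue law of the random normal matrix model. For other values of $\beta$ no determinantal structure is available.

As $N\to\infty$ the empirical measure converges to the equilibrium measure $\mu_V$, the probability measure which minimizes
$$\mathcal E^V(\mu)=\frac12\iint\g(x-y)\,d\mu(x)d\mu(y)+\int V\,d\mu .$$
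Its support $\Sigma$ is called the {\it droplet}. At the next order one considers
$$\Fluct(\xi):=\sum_{i=1}^N\xi(x_i)-N\int\xi\,d\mu_V .$$
When $\Sigma$ is connected and $\xi$ is smooth, $\Fluct(\xi)$ converges without normalization to a Gaussian.

This cannot persist in the {\it multi-cut regime}, where $\Sigma$ has several components. The number of particles in one component is then a smooth linear statistic, and it is an integer. Our goal is to find the law of these integers, and from it the law of every smooth linear statistic. The obstacle is that one must compute, up to $o(1)$, the cost in free energy of moving a single particle from one component to another, while the free energy itself is only known up to an error $N^{1-\kappa}$.

\subsection{Comparison with the literature}
For one-dimensional log gases the question is settled. Johansson \cite{Jo} proved the Central Limit Theorem (CLT) in the one-cut case. Oscillating corrections in the multi-cut case were found in \cite{BDE,Pa}, and established for all $\beta$ by Shcherbina \cite{Sh} and Borot--Guionnet \cite{BG}. These two proofs expand the free energy at fixed filling fractions down to $o(1)$. No such expansion is available in two dimensions for general $\beta$.

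In two dimensions, the CLT for $\beta=2$ and a connected droplet is due to Rider--Vir\'ag \cite{RV} and Ameur--Hedenmalm--Makarov \cite{AHM}. For all $\beta$ it was proven by Lebl\'e--Serfaty \cite{LS2} and Bauerschmidt--Bourgade--Nikula--Yau \cite{BBNY}, and Serfaty \cite{Se} extended it to varying temperatures and down to the microscale. The test functions in \cite{BBNY,Se} are supported in the bulk. In \cite{LS2} the droplet may be disconnected and $\xi$ may overlap its boundary, but $\xi$ must then satisfy one linear condition per component. These conditions exclude the particle numbers.

The closest results without these conditions concern $\beta=2$. Ameur--Charlier--Cronvall \cite{ACC1,ACC2} treated radial potentials, for which they discovered the discrete Gaussian law and the theta function. Ameur--Cronvall \cite{AC} treated a class of nonradial potentials with a ring-shaped gap. These works use orthogonal polynomials. Here we allow every $\beta$, any number of components and any smooth geometry. To our knowledge the result is new for each $\beta\ne2$, even for radial potentials, and it is new for general geometries when $\beta=2$.

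The main idea we use comes from \cite{LS2}, in the form given to it in \cite{Se}. The first two derivatives of the energy along a transport are controlled by the energy itself. Hence a free energy known with a large error for large perturbations is known with a small error for small ones. This is called the ``H\"older trick'' in \cite{Se}. Transports inside the droplet preserve the number of particles in each component, so we combine them with the insertion and removal of a particle, as in Widom's method \cite{Wi}. The observation that successive insertions hardly affect each other, so that the free energy is almost convex in the particle number, goes back for short-range gases to Dobrushin--Minlos \cite{DM} and Ginibre \cite{Gi}.

\section{Main results}

The parameter $\beta>0$ is fixed, and $\PP$, $\Esp$ refer to \eqref{gibbs}. We write $A\lesssim B$ when $A\le CB$ with $C$ independent of $N$ and of the configuration. We set $\jb y=1+|y|$ and identify measures with their densities.

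\subsection{Assumptions and further definitions}
We assume that
\begin{gather}
V\in C^\infty(\R^2),\qquad \liminf_{|x|\to\infty}V(x)/\log|x|>1,\label{A1}\\
\Sigma\text{ is the closure of an open set with smooth boundary, and }\Delta V>0\text{ on }\Sigma.\label{A2}
\end{gather}
Then $\mu_V=\frac1{2\pi}\Delta V\indic_\Sigma$, and for a suitable constant $c_V$ the function $\zeta:=\g*\mu_V+V-c_V$ vanishes on $\Sigma$. We make the usual nondegeneracy assumption
\begin{equation}\label{A3}
\zeta\ge c\min(\dist(\cdot,\Sigma)^2,1)\quad\text{for some }c>0 .
\end{equation}

Let $\Sigma_1,\dots,\Sigma_p$, $p\ge2$, be the components of $\Sigma$. They need not be simply connected. Fix disjoint bounded neighborhoods $U_j$ of the $\Sigma_j$, and let
$$\bN=(N_1,\dots,N_p),\qquad N_j:=\#\{i: x_i\in U_j\}.$$

We denote by $\xi^\Sigma$ the bounded continuous function equal to $\xi$ on $\Sigma$ and harmonic outside, and we write $(u,u')=\frac1{2\pi}\int_{\R^2}\nabla u\cdot\nabla u'$. With $h_j:=(\indic_{\Sigma_j})^\Sigma$, the {\it capacitance matrix} and the {\it flux vector} of $\xi$ are
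$$\CC_{jl}:=(h_j,h_l),\qquad \bq_j(\xi):=(\xi^\Sigma,h_j)=-\frac1{2\pi}\int_{\partial\Sigma_j}\partial_n\xi^\Sigma,$$
where the outer normal derivative is taken from outside $\Sigma$. The matrix $\CC$ is nonnegative and its kernel consists of the constant vectors. We let $\CC^{-1}$ be its inverse on the hyperplane of vectors with zero sum, to which $\bq(\xi)$ belongs. We also set
\begin{equation}\label{mv}
m(\xi):=\Big(\frac1\beta-\frac14\Big)\Big(\frac1{2\pi}\int_\Sigma\Delta\xi-\big(\xi^\Sigma,(\log\Delta V)^\Sigma\big)\Big),\qquad
v(\xi):=\frac1\beta(\xi^\Sigma,\xi^\Sigma).
\end{equation}
Finally, let $\Z^p_N:=\{n\in\Z^p:\sum_jn_j=N\}$ and
\begin{gather*}
\bar n_N:=N\big(\mu_V(\Sigma_j)\big)_{j\le p}-\Big(\frac1\beta-\frac14\Big)\bq(\log\Delta V),\\
Q(d):=\exp\Big(-\frac\beta2\,d\cdot\CC^{-1}d\Big),\qquad
\Theta_N(d):=\sum_{n\in\Z_N^p}Q(n-\bar n_N-d).
\end{gather*}

\subsection{The number of particles in each component}

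\begin{theo}[Discrete Gaussian law]\label{th1}
Let $\beta>0$ and assume \eqref{A1}--\eqref{A3}. Then
$$\lim_{N\to\infty}\ \sum_{n\in\Z_N^p}\Big|\PP(\bN=n)-\frac{Q(n-\bar n_N)}{\Theta_N(0)}\Big|=0 .$$
Moreover $\sup_N\Esp\, e^{t|\bN-\bar n_N|}<\infty$ for every $t$.
\end{theo}

The law of $\bN-\bar n_N$ thus oscillates with $\bar n_N$ modulo $\Z^p$. For two components separated by an annulus $r_1<|x|<r_2$, the weight of $N_1=n$ is $(r_1/r_2)^{\frac\beta2(n-\bar n_{N,1})^2}$. For $\beta=2$ this is the law found in \cite{ACC1}.

\subsection{General linear statistics}

\begin{theo}[Fluctuations in the multi-cut regime]\label{th2}
Let $\beta>0$, assume \eqref{A1}--\eqref{A3}, and let $\xi\in C^4_c(\R^2)$. As $N\to\infty$,
\begin{equation}\label{theta}
\Esp\big(e^{\Fluct(\xi)}\big)=e^{m(\xi)+\frac12v(\xi)}\,\frac{\Theta_N(\bq(\xi)/\beta)}{\Theta_N(0)}+o(1).
\end{equation}
With $c=\CC^{-1}\bq(\xi)$, the variable $\Fluct(\xi)-m(\xi)-c\cdot(\bN-\bar n_N)$ converges in law to a centered Gaussian of variance $v(\xi)-c\cdot\CC c/\beta$. In every subsequential joint limit it is independent of the limit of $\bN-\bar n_N$.
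\end{theo}

By Cram\'er's theorem, a nonconstant discrete variable plus an independent variable is never Gaussian. The conditions of \cite{LS2} are therefore also necessary.

\begin{coro}
$\Fluct(\xi)$ converges to a Gaussian along some subsequence if and only if $\bq(\xi)=0$.
\end{coro}

\subsection{Outline of the proof}
Let $\nu$ be a smooth density in the interior of $\Sigma$, of mass $1$ in one component and $-1$ in another. Replacing $V$ by $V-\frac kN\g*\nu$ leaves the droplet unchanged and moves $k$ units of background charge. The corresponding next-order partition function $\K_k$ satisfies
$$\log(\K_k/\K_0)=k\lambda+O(k^2/N+N^{1-\kappa})$$
with an explicit $\lambda$. We need information at $k=1$, where this says nothing.

We pass from system $k$ to system $k+1$ by a {\it move}: one particle is taken from the second component and put at a point of the first, and all the others are transported. The move has a Radon--Nikodym weight $W$, about which we prove two deterministic estimates.

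First, $W$ is bounded for most moves (Proposition \ref{first}). The gradient of the transport decays like $|y|^{-2}$, so the usual bound on the first variation of the energy loses a factor $\log N$. However, as a function of the insertion point, this first variation is a Calder\'on--Zygmund transform of the stress tensor, and the weak $L^1$ inequality removes the loss.

Second, performing one move changes the truncated average of $W$ over all moves by only $N^{-1}\log^5N$ (Proposition \ref{second}). This is a bound on a mixed second derivative of the energy along two transports.

If that average exceeded $e^\lambda$ on a set of non-negligible probability, we could perform $N^{1-\kappa/2}$ moves in a row, each with the same excess, and contradict the expansion of $\K_k$. This yields an inequality between the probabilities of neighboring values of $\bN$. Exchanging the two components turns it into an equality, and varying $\nu$ gives the independence. No move touches $\partial\Sigma$, whose contribution is taken from \cite{LS2}.

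\subsection{Plan of the paper}
Section \ref{sec3} states the two results on Coulomb gases that we quote and derives a priori bounds. Section \ref{sec4} defines the move and states the two estimates. Section \ref{sec5} contains the iteration, and Section \ref{sec6} proves the theorems. The two estimates are proven in Appendix \ref{app}.

\section{Preliminaries}\label{sec3}

\subsection{Two known results}
The first is \cite[Theorem 1]{LS2}, which is proven there through the convergence of Laplace transforms.

\begin{prop}[CLT for zero flux]\label{clt}
If $\xi\in C_c^4(\R^2)$ and $\bq(\xi)=0$, then $\Esp\, e^{t\Fluct(\xi)}\to e^{tm(\xi)+t^2v(\xi)/2}$ for every real $t$.
\end{prop}

For $\ba\in\Z^p$ with zero sum, let $\mathcal N(\ba)$ be the set of $\nu\in C_c^\infty(\mathring\Sigma)$ such that $\int_{\Sigma_j}\nu=\ba_j$ for all $j$. For such $\nu$ put
$$\xi_\nu:=\g*\nu,\qquad V_\sigma:=V-\sigma\xi_\nu .$$
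Since $\g*(\mu_V+\sigma\nu)+V_\sigma=\g*\mu_V+V$, for small $\sigma$ the equilibrium measure of $V_\sigma$ is $\mu_{V_\sigma}=\mu_V+\sigma\nu$, with the same $\Sigma$ and the same $\zeta$.

The second result is \cite[Theorem 1.1]{BBNY}; see also \cite[Theorem 2]{Se}, and \cite{LS1} for the expansion without a rate. Its error term depends on the potential through $\Sigma$, $\zeta$, a lower bound on the density and bounds on finitely many derivatives. These data are uniform along the family $V_\sigma$, for which we state it.

\begin{prop}[Free energy expansion]\label{free}
There are $\kappa\in(0,1)$, $\sigma_0>0$ and $c_\beta\in\R$ such that, uniformly in $|\sigma|\le\sigma_0$,
$$\log Z_{N,\beta}^{V_\sigma}=-\beta N^2\mathcal E^{V_\sigma}(\mu_{V_\sigma})+\frac\beta4N\log N+c_\beta N-\Big(1-\frac\beta4\Big)N\int\mu_{V_\sigma}\log\mu_{V_\sigma}+O(N^{1-\kappa}).$$
\end{prop}

\subsection{Splitting and partition functions}
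We call $\ba$ {\it elementary} if it has one entry $\ba_{j_+}=1$, one entry $\ba_{j_-}=-1$, and all others zero. Except in Section \ref{sec6}, we fix an elementary $\ba$ and $\nu\in\mathcal N(\ba)$. Constants may depend on $\nu$, and $N$ is large.

We dilate space by $L:=\sqrt N$. Let $k_N:=\lfloor N^{1-\kappa/2}\rfloor$, and for real $k\in[0,k_N+2]$ let
$$\mu_k(y):=\Big(\mu_V+\frac kN\nu\Big)\Big(\frac yL\Big),$$
which has mass $N$. For a dilated configuration $X$ and a density $\mu$ of mass $N$, define
$$\F(X,\mu):=\frac12\iint_{y\ne y'}\g(y-y')\,d\rho(y)d\rho(y'),\qquad \rho=\sum_i\delta_{x_i}-\mu,$$
and
$$w_k(X):=\exp\Big(-\beta\F(X,\mu_k)-\beta N\sum_i\zeta(x_i/L)\Big),\qquad \K_k:=\int w_k(X)\,dX .$$
Expanding $\F$ shows that the Hamiltonian with potential $V_{k/N}$, evaluated at $X/L$, equals
$$N^2\mathcal E^{V_{k/N}}(\mu_{V_{k/N}})-\tfrac14N\log N+\F(X,\mu_k)+N\textstyle\sum_i\zeta(x_i/L).$$
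So $\PP_k:=w_k/\K_k$ is the dilated Gibbs measure for $V_{k/N}$, and we identify $\PP_0$ with $\PP$. We also have
\begin{equation}\label{tilt}
w_k/w_0=\exp\big(k\beta\,\Fluct(\xi_\nu)-\tfrac12k^2\beta^2v(\xi_\nu)\big).
\end{equation}
By Proposition \ref{free}, $\log\K_k=N\log N+O(N)$ and
\begin{equation}\label{Kk}
\log\frac{\K_k}{\K_0}=k\lambda+O(N^{1-\kappa}),\qquad
\lambda:=-\Big(1-\frac\beta4\Big)\int\nu\log\mu_V=\beta m(\xi_\nu).
\end{equation}
Comparing the partition functions at $\beta$ and $\beta/2$ gives
\begin{equation}\label{apriori}
\log\Esp_{\PP_k}\exp\Big(\frac\beta2\F(X,\mu_k)+\frac\beta2N\sum_i\zeta(x_i/L)\Big)\lesssim N .
\end{equation}
Hence, for a large constant $C_0$,
\begin{equation}\label{good}
\G_k:=\{X:\F(X,\mu_k)\le C_0N\}\quad\text{satisfies}\quad\PP_k(\G_k^c)\le e^{-N}.
\end{equation}

\subsection{Electric formulation}
Let $\eta=R^{-2}\eta^0(\cdot/R)$, where $\eta^0$ is a smooth radial probability density supported in the unit disc and $R$ is a constant chosen in Lemma \ref{transport}. Write $\eta_z=\eta(\cdot-z)$ and
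$$G:=-\frac1{2\pi}\nabla(\g*\eta),\qquad f:=\g-\g*\eta,\qquad S:=-\frac1{2\pi}\nabla f .$$
Then $\dive G=\eta$, $G(0)=0$, $|\nabla^jG(y)|\lesssim\jb y^{-1-j}$ and $\dive S=\delta_0-\eta$. By Newton's theorem, $f\ge0$ and $f$ vanishes outside $B(0,R)$.

For $\rho=\sum_i\delta_{x_i}-\mu_k$, the electric field and its regularization are $E:=-\frac1{2\pi}\nabla\g*\rho$ and $\bar E:=G*\rho$. Thus $\dive E=\rho$ and $E=\bar E+S*\rho$. The letter $B$ will range over the unit squares of $\Z^2$, and we put
$$e_B:=\|\bar E\|_{L^2(B)}+\|E\|_{L^1(B)}+|\rho|(B)+\indic_{B\cap L\Sigma\ne\emptyset}.$$

\begin{lem}\label{energy}
We have $\F(X,\mu_k)\ge-CN$. If $X\in\G_k$ then $\sum_Be_B^2\lesssim N$, and $\int\varphi(y/L)\,d\rho(y)=O(L)$ for each fixed $\varphi\in C_c^1(\R^2)$.
\end{lem}
\begin{proof}
The function $\g-\g*\eta*\eta$ is nonnegative and integrable, and $\mu_k$ is bounded. Replacing $\g$ by $\g*\eta*\eta$ and restoring the diagonal thus gives Onsager's bound $\F(X,\mu_k)\ge\pi\int|\bar E|^2-CN$. On $\G_k$ it follows that $\bar E$ and $\eta*\eta*\rho=\dive(\eta*\bar E)$ have squared $L^2$ norms $O(N)$. Since $\eta*\eta$ is nonnegative, and positive near $0$, we get $\sum_B|\rho|(B)^2\lesssim N$. The bound on $E$ follows because $S$ is integrable and compactly supported. Finally $\int\varphi(y/L)\,d\rho=-L^{-1}\int\nabla\varphi(y/L)\cdot E$.
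\end{proof}

Fix $\chi_j\in C_c^\infty(U_j)$ equal to $1$ on a neighborhood $U_j'$ of $\Sigma_j$. Let $O_N$ be the number of particles outside $\bigcup_jU_j'$, in the original scale.

\begin{lem}\label{outliers}
$\PP(O_N>0)\to0$, and $\sup_N\Esp\, e^{tO_N}<\infty$ for every $t$.
\end{lem}
\begin{proof}
By \eqref{apriori}, Lemma \ref{energy} and Jensen's inequality, $\Esp\exp(t\sum_i\zeta(x_i))\le e^{Ct}$ for $0\le t\le\beta N/2$. With \eqref{A3} this gives the second claim. Since $\zeta\to\infty$ at infinity, it also shows that all particles lie in a fixed compact set with probability tending to $1$. If $\xi\ge0$ is smooth with compact support in $\Sigma^c$, then $\bq(\xi)=0$ and $m(\xi)=v(\xi)=0$. So $\sum_i\xi(x_i)\to0$ in probability by Proposition \ref{clt}, and the first claim follows.
\end{proof}

\section{Moving a particle through transport}\label{sec4}

\subsection{Choice of transport}
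Choose closed discs $D^\pm$ whose concentric dilates satisfy $4D^\pm\subset\mathring\Sigma_{j_\pm}\setminus\supp\nu$. Choose smooth cutoffs $\chi^\pm$ supported in $4D^\pm$ and equal to $1$ on $3D^\pm$. For $z\in D^+$ and $x\in D^-$, the function
$$y\mapsto-\nabla\chi^+(y)\cdot\frac{y-z}{2\pi|y-z|^2}+\nabla\chi^-(y)\cdot\frac{y-x}{2\pi|y-x|^2}-\nu(y)$$
is supported in a fixed compact subset of $\mathcal O:=\mathring\Sigma\setminus(2D^+\cup2D^-)$, and has integral zero on each component of $\mathcal O$. Bogovskii's operator \cite[Section III.3]{Ga} is linear, so this function equals $\dive_yJ^0(y,z,x)$ with $J^0$ smooth in all variables and supported, in $y$, in a fixed compact subset of $\mathcal O$.

In the dilated scale, for $z\in LD^+$ and $x\in LD^-$, let
$$J(y):=\chi^+(\tfrac yL)\,G(y-z)-\chi^-(\tfrac yL)\,G(y-x)+\tfrac1LJ^0(\tfrac yL,\tfrac zL,\tfrac xL).$$
Since $G(y)=y/(2\pi|y|^2)$ for $|y|\ge R$, we have
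\begin{equation}\label{divJ}
\dive J=\eta_z-\eta_x-(\mu_{k+1}-\mu_k),\qquad J(z)=J(x)=0 .
\end{equation}
We define
$$\psi=\psi_{k,z,x}:=J/\mu_k,\qquad\Phi_t:=\id+t\psi,\qquad\Phi:=\Phi_1,\qquad\omega(y):=\jb{y-z}^{-1}+\jb{y-x}^{-1}.$$

We need to record that $\psi$ changes slowly when $y,z,x$ are translated together. Call {\it symbol of order $j$} a function of $(y,z,x,k,t)$, $t\in[0,1]$, which vanishes unless $y/L$ lies in a fixed compact subset of $\mathring\Sigma$, and which can be written
$$P(y-z,\,y-x,\,\mathsf s),\qquad \mathsf s=(y/L,z/L,x/L,k/N,t),$$
where, for all multi-indices and for $|u|,|u'|\lesssim L$,
\begin{equation}\label{symbol}
|\partial_u^a\partial_{u'}^{a'}\partial_{\mathsf s}^{a''}P(u,u',\mathsf s)|\lesssim\big(\jb u^{-1}+\jb{u'}^{-1}\big)^j\jb u^{-|a|}\jb{u'}^{-|a'|}.
\end{equation}
Such a function is $O(\omega^j)$. Orders add under products. Differentiating in $y$, or dividing by $L$, raises the order by one.

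We write $\#$ for the push-forward. As in \cite[Appendix A]{Se} we transport vector fields, using the Piola identity
\begin{equation}\label{piola}
\Phi^{-1}\#(\dive A)=\dive\big(\adj(D\Phi)\,A\circ\Phi\big).
\end{equation}
It holds in the sense of distributions for $A\in L^1_{\rm loc}$ and any orientation-preserving smooth diffeomorphism.

\begin{lem}\label{transport}
If $R$ is large enough, $\psi$ is a symbol of order $1$ and $|D\psi|\le\frac14$. The maps $\Phi_t$ are diffeomorphisms which fix $z$, $x$ and each point outside $L\Sigma$. Moreover
\begin{equation}\label{pull}
\Phi_t^{-1}\#\mu_{k+t}=\mu_k+t(\eta_z-\eta_x)+\dive r_t,
\end{equation}
where $r_t$ is a symbol of order $3$.
\end{lem}
\begin{proof}
The density $\mu_k$ is a smooth function of $(y/L,k/N)$ and is bounded below near $\supp J$. Also $|DG|\le CR^{-2}$ with $C$ independent of $R$. This gives the first assertions. Next, by \eqref{piola},
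$$\frac d{d\tau}\big(\mu_{k+t}(\Phi_\tau)\det D\Phi_\tau\big)=\dive\big(\mu_{k+t}(\Phi_\tau)\adj(D\Phi_\tau)\psi\big).$$
Integrating over $[0,t]$ and using \eqref{divJ}, we obtain \eqref{pull} with
$$r_t=\int_0^t\big(\mu_{k+t}(\Phi_\tau)\adj(D\Phi_\tau)-\mu_kI\big)\psi\,d\tau .$$
Each term of the bracket carries a factor $D\psi$, $\psi/L$ or $1/N$, so $r_t$ has order $3$.
\end{proof}

\subsection{The move and its weight}
Let $k\le k_N$ be an integer. A {\it move} for $X$ is a pair $\alpha=(i,z)$ with $x:=x_i\in LD^-$ and $z\in LD^+$. It produces the configuration $Y=\T_k(X,\alpha)$ given by
$$y_i=z,\qquad y_j=\Phi(x_j)\quad(j\ne i).$$
It changes $\bN$ into $\bN+\ba$ and does not change $\sum_j\zeta(x_j/L)$. Its weight is
\begin{equation}\label{defW}
W_k(X,\alpha):=e^{-\beta(\F(Y,\mu_{k+1})-\F(X,\mu_k))}\prod_{j\ne i}\det D\Phi(x_j).
\end{equation}
The map $(X,i,z)\mapsto(Y,i,x)$ is a bijection onto the triples with $y_i\in LD^+$ and $x\in LD^-$, because $\Phi$ depends only on $(k,z,x)$. Its Jacobian is the product in \eqref{defW}.

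Fix nonnegative $\varphi^\pm\in C_c^\infty(\mathring D^\pm)$ with $\int\varphi^+d\mu_V=\int\varphi^-dx=1$, and write $\varphi(\alpha):=\varphi^+(z/L)\varphi^-(x/L)$. Let $d\alpha$ be $N^{-2}$ times the counting measure in $i$ times $dz$. Given $Y$, let $\pi'_Y$ be the measure $N^{-2}\varphi^+(y_i/L)\varphi^-(x/L)\,dx$ on pairs $(i,x)$. The change of variables reads, for $H\ge0$,
\begin{equation}\label{cov}
\iint H(X,\alpha)\,W_k(X,\alpha)\,\varphi(\alpha)\,d\alpha\;w_k(X)\,dX=\iint H(X,\alpha)\,d\pi'_Y\;w_{k+1}(Y)\,dY .
\end{equation}
On the right, $(X,\alpha)$ is the preimage of $(Y,i,x)$. By Lemma \ref{energy}, the total mass of $\pi_Y'$ satisfies
\begin{equation}\label{mass}
|\pi'_Y|\lesssim1\ \text{ for all }Y,\qquad|\pi'_Y|=1+O(1/L)\ \text{ for }Y\in\G_{k+1}.
\end{equation}

To discard particles in very crowded regions we use the cutoff
$$\gamma_i(X):=\Big(1-\frac1{\log N}\sum_j\jb{x_j-x_i}^{-3}\Big)_+ .$$
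Let $\pi_X$ be the restriction of $d\alpha$ to $\{\varphi(\alpha)\gamma_i(X)>0\}$. A unit square contains $O(\log N)$ points with $\gamma_i>0$. Therefore
\begin{equation}\label{spread}
|\pi_X|\lesssim1,\qquad\pi_X(z\in B)+\pi_X(x\in B)\lesssim N^{-1}\log N\quad\text{for every }B .
\end{equation}
For $M\ge1$, the truncated average weight is
$$\W_k(X):=\int\varphi(\alpha)\,\gamma_i(X)\min\big(W_k(X,\alpha),M\big)\,d\pi_X(\alpha)\ \lesssim M .$$
The two estimates below hold uniformly in $k\le k_N$.

\begin{prop}[Most moves have bounded weight]\label{first}
For every $\ep>0$ there is $M$ such that, for $N$ large and all $Y\in\G_{k+1}$,
$$\int\gamma_i(X)\min\Big(1,\frac M{W_k(X,\alpha)}\Big)\,d\pi'_Y\ge1-\ep .$$
\end{prop}

\begin{prop}[One move hardly affects the others]\label{second}
For all $M\ge1$ and $X\in\G_k$,
$$\int\Big(\W_k(X)-\W_{k+1}\big(\T_k(X,\tilde\alpha)\big)\Big)_+d\pi_X(\tilde\alpha)\lesssim M\,\frac{\log^5N}N .$$
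\end{prop}

\section{Comparing partition functions}\label{sec5}

The next lemma takes the place of the H\"older trick of \cite[Section 7]{Se}.

\begin{lem}\label{trick}
For all fixed $M\ge1$ and $\ep>0$, we have $\PP\big(\W_0\ge(1+3\ep)e^\lambda\big)\to0$.
\end{lem}
\begin{proof}
Suppose that this probability stays above some $2c>0$ along a subsequence. Let $b:=N^{-1+\kappa/4}$, so that $k_Nb\to0$, and set
$$\mathcal A_k:=\{X\in\G_k:\W_k(X)\ge(1+3\ep)e^\lambda-kb\},\qquad u_k:=\int_{\mathcal A_k}w_k .$$
Then $u_0\ge c\K_0$. For $X\in\mathcal A_k$, call a move $\alpha$ {\it good} if $\W_{k+1}(\T_k(X,\alpha))\ge\W_k(X)-b$. By Proposition \ref{second} and Markov's inequality, the other moves have $\pi_X$-measure $o(1)$. Hence, uniformly in $k\le k_N$,
$$\int_{\rm good}W_k(X,\alpha)\,\varphi(\alpha)\,d\alpha\ge\W_k(X)-o(1)\ge(1+2\ep)e^\lambda .$$
A good move sends $\mathcal A_k$ into $\mathcal A_{k+1}\cup\G_{k+1}^c$. We apply \eqref{cov} to the indicator function of $\{X\in\mathcal A_k,\ \alpha\text{ good}\}$. With \eqref{mass} and \eqref{good} this gives
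$$(1+2\ep)e^\lambda u_k\le(1+o(1))\,u_{k+1}+Ce^{-N}\K_{k+1}.$$
By \eqref{Kk} the last term is at most $e^{-N/2}\K_0$. Since $k_N=o(N)$, this is negligible compared with $e^{k\lambda}\K_0$. By induction, $u_k\ge c(1+\ep)^ke^{k\lambda}\K_0$ for all $k\le k_N$. But $u_k\le\K_k$, so \eqref{Kk} yields $k_N\log(1+\ep)\lesssim N^{1-\kappa}$, which is false for large $N$.
\end{proof}

\begin{prop}[Cost of moving one particle]\label{cost}
Let $\ba$ be elementary and $\nu\in\mathcal N(\ba)$. For any sequence $n=n(N)\in\Z^p$,
\begin{equation}\label{costeq}
\Esp\Big(e^{\beta(\Fluct(\xi_\nu)-m(\xi_\nu))-\frac12\beta^2v(\xi_\nu)}\,\indic_{\bN=n+\ba}\Big)\le\PP(\bN=n)+o(1).
\end{equation}
Moreover $\sup_N\Esp\, e^{t\Fluct(\xi_\nu)}<\infty$ for every $t>0$.
\end{prop}
\begin{proof}
Fix $\ep\in(0,\frac12)$ and let $M$ be given by Proposition \ref{first}. For $I\subset\Z^p$, apply \eqref{cov} to $H=\indic_{\bN(X)\in I}\,\gamma_i\min(1,M/W_k)$. We obtain
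\begin{equation}\label{onestep}
(1-\ep)\int_{\G_{k+1}\cap\{\bN\in I+\ba\}}w_{k+1}\le\int_{\{\bN\in I\}}\W_k\,w_k .
\end{equation}
For $I=\Z^p$ this gives $\K_{k+1}\lesssim\K_k$. So $\K_k/\K_0$ is bounded for each fixed $k$, and \eqref{tilt} yields the last assertion. For $k=0$ and $I=\{n\}$, using Lemma \ref{trick}, $\W_0\lesssim M$ and \eqref{good}, it gives
$$\frac{1-\ep}{\K_0}\int_{\{\bN=n+\ba\}}w_1\le(1+3\ep)e^\lambda\,\PP(\bN=n)+o(1).$$
As $\ep$ is arbitrary, \eqref{tilt} and $\lambda=\beta m(\xi_\nu)$ turn this into \eqref{costeq}.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{sec6}

We return to the original scale and write $D_N:=\bN-\bar n_N$. For a bounded $C^4$ function $\xi$ let
$$c=\CC^{-1}\bq(\xi),\qquad\xi^\circ:=\sum_j\chi_j\,(\xi-c_j),\qquad \Gamma_N(\xi):=\Fluct(\xi^\circ)-m(\xi^\circ).$$
Then $\xi^\circ\in C^4_c$, $\bq(\xi^\circ)=0$ and $v(\xi)=v(\xi^\circ)+c\cdot\CC c/\beta$. By \eqref{mv}, $\bar n_{N,j}=N\mu_V(\Sigma_j)+m(\chi_j)$. Consequently
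\begin{equation}\label{decomp}
\Fluct(\xi)-m(\xi)=\Gamma_N(\xi)+c\cdot D_N+O(O_N).
\end{equation}
By Proposition \ref{clt} and linearity, any finite family of variables $\Gamma_N(\xi)$ converges to a centered Gaussian family with variances $v(\xi^\circ)$, and has bounded exponential moments.

\smallskip
{\bf Step 1} (Tightness). For $\nu\in\mathcal N(\ba)$ we have $\xi_\nu^\Sigma=\xi_\nu$ and $\bq_j(\xi_\nu)=\int h_j\nu=\ba_j$. Apply \eqref{decomp} to $\xi_\nu$ and use Proposition \ref{cost}, Lemma \ref{outliers} and H\"older's inequality. It follows that $\Esp\exp(t\,\CC^{-1}\ba\cdot D_N)$ is bounded for every $t>0$ and every elementary $\ba$. The vectors $\CC^{-1}\ba$ form a symmetric set which spans the zero-sum hyperplane, and $|\sum_jD_{N,j}|\le O_N$. So $|D_N|$ has bounded exponential moments of all orders.

\smallskip
{\bf Step 2} (Approximation). We claim that for any $\xi$, any $t\in\R$ and any elementary $\ba$,
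\begin{equation}\label{dense}
\inf_{\nu\in\mathcal N(\ba)}v(\beta\xi_\nu^\circ-t\xi^\circ)=0 .
\end{equation}
Work in the Hilbert space of functions with gradient in $L^2(\R^2)$, modulo constants. If $u$ is orthogonal to all $\xi_{\nu'}$ with $\nu'\in\mathcal N(0)$, then $\int u\nu'=0$ for all such $\nu'$, so $u$ is constant on each $\Sigma_j$. Thus $u$ is a combination of the $h_j$ plus a function vanishing on $\Sigma$. Both are orthogonal to $\phi^\Sigma$ whenever $\bq(\phi)=0$. Every such $\phi^\Sigma$ therefore lies in the closure of $\{\xi_{\nu'}:\nu'\in\mathcal N(0)\}$. Now fix $\nu_0\in\mathcal N(\ba)$, apply this to $\phi=t\xi^\circ/\beta-\xi^\circ_{\nu_0}$, and take $\nu=\nu_0+\nu'$.

\smallskip
{\bf Step 3} (Identification of the limit). Fix $\xi$. Take any subsequence along which $\bar n_N$ converges modulo $\Z^p$, say to $\bar n$, and $(D_N,\Gamma_N(\xi))$ converges in law to some $(D,\Gamma)$. By Lemma \ref{outliers}, $D$ takes its values in $\Lambda:=\{d\in\Z^p-\bar n:\sum_jd_j=0\}$.

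Let $d\in\Lambda$, let $\ba$ be elementary and $\nu\in\mathcal N(\ba)$. Along a further subsequence, $\Gamma_N(\xi_\nu)$ converges jointly with the pair above to some $\Gamma_\nu$. Insert \eqref{decomp} into \eqref{costeq} and note that, with $c=\CC^{-1}\ba$,
$$\exp\Big(\beta c\cdot(d+\ba)-\frac\beta2c\cdot\CC c\Big)=\frac{Q(d)}{Q(d+\ba)}.$$
Fatou's lemma gives
$$\frac1{Q(d+\ba)}\,\Esp\Big(e^{\beta\Gamma_\nu-\frac12\beta^2v(\xi_\nu^\circ)}\indic_{D=d+\ba}\Big)\le\frac{\PP(D=d)}{Q(d)}.$$
The pair $(\Gamma,\Gamma_\nu)$ is Gaussian, and $\beta\Gamma_\nu-t\Gamma$ has variance $v(\beta\xi_\nu^\circ-t\xi^\circ)$. By \eqref{dense} we deduce that, for every $t$,
\begin{equation}\label{limineq}
\frac1{Q(d+\ba)}\,\Esp\Big(e^{t\Gamma-\frac12t^2v(\xi^\circ)}\indic_{D=d+\ba}\Big)\le\frac{\PP(D=d)}{Q(d)}.
\end{equation}

Take $t=0$. Since $-\ba$ is also elementary, and elementary steps connect $\Lambda$, the ratio $\PP(D=d)/Q(d)$ is constant on $\Lambda$. Then \eqref{limineq} says that $\Esp(e^{t\Gamma-t^2v(\xi^\circ)/2}\indic_{D=d})\le\PP(D=d)$ for all $d\in\Lambda$. Both sides sum to $1$, so equality holds for all $d$ and $t$. Hence $\Gamma$ is independent of $D$.

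\smallskip
{\bf Step 4} (Conclusion). By Step 1, every subsequence has a further subsequence as in Step 3. Along it the mass functions converge, and so converge in $\ell^1$. This proves Theorem \ref{th1}, and with \eqref{decomp} the last two assertions of Theorem \ref{th2}. All terms in \eqref{decomp} have bounded exponential moments, so
$$\Esp\, e^{\Fluct(\xi)}=e^{m(\xi)+\frac12v(\xi^\circ)}\,\frac1{\Theta_N(0)}\sum_{n\in\Z^p_N}e^{c\cdot(n-\bar n_N)}Q(n-\bar n_N)+o(1).$$
Since $e^{c\cdot d}Q(d)=e^{c\cdot\CC c/(2\beta)}Q(d-\CC c/\beta)$ and $\CC c=\bq(\xi)$, this is \eqref{theta}. \qed

\appendix
\section{Proof of Propositions \ref{first} and \ref{second}}\label{app}

The function $\omega$ varies by at most a constant factor over bounded distances, and $\omega(B)$ denotes its value at the center of $B$. Electric fields of neutral systems are $O(|y|^{-2})$ at infinity, which justifies the integrations by parts below.

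\subsection{Estimating the first variation}
We prove Proposition \ref{first}. Fix $Y\in\G_{k+1}$, and let $\rho,E,\bar E,e_B$ be attached to $(Y,\mu_{k+1})$. They do not depend on $(i,x)$. Recall that $z=y_i$. Call a function of $(i,x)$ {\it tight} if the $\pi'_Y$-measure of the set where its modulus exceeds $M$ tends to $0$ as $M\to\infty$, uniformly in $N$, $k$ and $Y$. By \eqref{mass}, it suffices to show that $(\log W_k)_+$ and $\sum_j\jb{x_j-x}^{-3}$ are tight.

\smallskip
{\bf Step 1} (A criterion). Let $U$ be a function on $\R^2$, independent of $(i,x)$, such that
\begin{equation}\label{weak}
\#\{B:\ B\cap L\Sigma\ne\emptyset,\ \sup\nolimits_B|U|>M\}\lesssim N/M\qquad\text{for all }M>0 .
\end{equation}
Then $U(x)$ is tight. So is $U(z)$: by Cauchy--Schwarz and Lemma \ref{energy}, these squares contain $O(N/\sqrt M)$ particles. Markov's inequality gives \eqref{weak} for $U(y)=\sum_B(\jb{B-y}^{-5/2}+L^{-1}\jb{B-y}^{-1})e_B^2$. Hence
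$$\Upsilon:=1+\sum_B\big(\omega(B)^{5/2}+L^{-1}\omega(B)\big)e_B^2\quad\text{is tight.}$$

We have $|x_j-y_j|\lesssim1$ for $j\ne i$, so $\sum_j\jb{x_j-x}^{-3}\lesssim\Upsilon$. By \eqref{divJ},
$$\log\det D\Phi=\dive\psi+O(\omega^4)=O(\omega^3+\omega/L),$$
so the logarithm of the product in \eqref{defW} is $O(\Upsilon)$. It remains to bound $\F(X,\mu_k)-\F(Y,\mu_{k+1})$ from above. We go from $(Y,\mu_{k+1})$ to $(X,\mu_k)$ through the two intermediate systems
$$(Y,\Phi\#\mu^*)\quad\text{and}\quad(\Phi^{-1}Y,\mu^*),\qquad\mu^*:=\mu_k+\eta_z-\eta_x .$$

\smallskip
{\bf Step 2} (Correcting the background). Let $\check\rho:=\sum_j\delta_{y_j}-\Phi\#\mu^*$ and $\check E:=G*\check\rho$. By \eqref{pull} and \eqref{piola},
\begin{equation}\label{check}
\check\rho-\rho=\Phi\#(\dive r_1)=\dive\check r,\qquad|\check r|\lesssim\omega^3,\qquad|\check\rho-\rho|+|\check E-\bar E|\lesssim\omega^2,
\end{equation}
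with $\check r$ supported in $L\Sigma$. For the last bound we used $\jb\cdot^{-2}*\jb\cdot^{-3}\lesssim\jb\cdot^{-2}$. Therefore
$$\F(Y,\Phi\#\mu^*)-\F(Y,\mu_{k+1})=2\pi\int E\cdot\check r+O(\|\check r\|_{L^2}^2)=O(\Upsilon).$$

\smallskip
{\bf Step 3} (Expanding along the transport). Write $\Phi^{-1}=\id+\theta$. Then $|D\theta|\le\frac13$, $|\nabla^j\theta|\lesssim\omega^{1+j}$ for $j\le2$, and $D\theta=-D\psi+O(\omega^4)$. With $\delta\theta:=\theta(y)-\theta(y')$,
\begin{equation}\label{var}
\F(\Phi^{-1}Y,\mu^*)-\F(Y,\Phi\#\mu^*)=\frac12\iint_{y\ne y'}\big(\g(y-y'+\delta\theta)-\g(y-y')\big)\,d\check\rho\,d\check\rho .
\end{equation}
Split $\g=\g_0+\g_1$ with $\g_1=\g*\eta*\eta$. The kernel $\g_0$ has compact support and $|\nabla^j\g_0(y)|\lesssim|y|^{-j}$ for $j=1,2$. So its contribution to the integrand is
\begin{equation}\label{t1}
-\nabla\g_0(y-y')\cdot D\psi(y)(y-y')+O\big(\omega(y)^3\indic_{|y-y'|\le C}\big).
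\end{equation}

The part of the contribution of $\g_1$ which is linear in $\theta$ is $-2\pi\int\theta\cdot(\eta*\check E)\,d\check\rho$. Since $\check E$ is a gradient and $\dive\check E=\eta*\check\rho$, it equals
\begin{equation}\label{t2}
2\pi\int D\theta:\Big(\check E\otimes\check E-\frac12|\check E|^2I\Big)-2\pi\iint\delta\theta\cdot\check E(y')\,\eta(y-y')\,d\check\rho(y)\,dy' .
\end{equation}

The rest of the contribution of $\g_1$ has the smooth kernel
$$H(y,y')=\int_0^1(1-\tau)\,D^2\g_1(y-y'+\tau\delta\theta)[\delta\theta,\delta\theta]\,d\tau,$$
which vanishes on the diagonal. Let $\omega=\omega(y)$, $\omega'=\omega(y')$, $\bar\omega=\max(\omega,\omega')$ and $l=\jb{y-y'}$. We have $|\delta\theta|\lesssim\min(\bar\omega,l\bar\omega^2)$, and $|\nabla^j\g_1|\lesssim\jb\cdot^{-j}$ for $j\ge1$. Thus
$$|\nabla_y\nabla_{y'}H|\lesssim\omega^2\omega'^2l^{-2}+\bar\omega^2|\delta\theta|\,l^{-3}+|\delta\theta|^2l^{-4}\lesssim\omega^2\omega'^2l^{-2}+\bar\omega^{5/2}l^{-3}.$$
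We integrate by parts in both variables, using $\check\rho=\dive(E+\check r)$, and find
$$\Big|\iint H\,d\check\rho\,d\check\rho\Big|\lesssim\sum_{B,B'}\big(\omega^2\omega'^2l^{-2}+\bar\omega^{5/2}l^{-3}\big)e_Be_{B'}\lesssim\Upsilon .$$
For the first term we used $2\omega^2\omega'^2e_Be_{B'}\le\omega^{5/2}\omega'^{3/2}e_B^2+\omega^{3/2}\omega'^{5/2}e_{B'}^2$ and $\sum_{B'}\omega'^{3/2}l^{-2}\lesssim1$. For the second we used $\jb\cdot^{-5/2}*\jb\cdot^{-3}\lesssim\jb\cdot^{-5/2}$.

In \eqref{t2} we may replace $D\theta$ by $-D\psi$, and $\delta\theta$ by $-D\psi(y)(y-y')$, at a cost $O(\Upsilon)$. The main terms of \eqref{t1} and \eqref{t2} are then integrals of $D\psi=O(\omega^2)$ against quadratic expressions in $(\check\rho,\check E)$ with bounded coefficients and bounded range. By \eqref{check}, replacing $(\check\rho,\check E)$ by $(\rho,\bar E)$ in them also costs $O(\Upsilon)$. So \eqref{var} equals
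\begin{equation}\label{stress}
\int D\psi:dT+O(\Upsilon),\qquad|T|(B)\lesssim\sum_{B':\,\dist(B,B')\le C}e_{B'}^2 ,
\end{equation}
where the matrix-valued measure $T$, the stress tensor, {\it does not depend on} $(i,x)$.

\smallskip
{\bf Step 4} (The singular integral). Let $T^\pm:=\chi^\pm(\cdot/L)\,T/\mu_k$, which has total variation $O(N)$. Let $U^\pm(y):=\int DG(y'-y):dT^\pm(y')$. By the definition of $\psi$,
$$\int D\psi:dT=U^+(z)-U^-(x)+O(\Upsilon).$$
The function $U^\pm$ is a sum of second-order Riesz transforms of the entries of $\eta*T^\pm$. The Calder\'on--Zygmund inequality \cite[Chapter II]{St} gives $|\{|U^\pm|>M\}|\lesssim N/M$. Since $|D^2G|\lesssim\jb\cdot^{-3}$, the oscillations of $U^\pm$ over the unit squares have sum $O(N)$. Together these two facts give \eqref{weak}. Hence \eqref{var} is tight.

\smallskip
{\bf Step 5} (The jump). The configurations $X$ and $\Phi^{-1}Y$ differ only in the $i$th point, which is $x$ in the first and $z$ in the second. The corresponding total charges are $\rho^*+(\delta_x-\eta_x)$ and $\rho^*+(\delta_z-\eta_z)$, where $\rho^*=\sum_{j\ne i}\delta_{x_j}+\eta_x-\mu_k$. Since $\g*(\delta_0-\eta)=f\ge0$,
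$$\F(X,\mu_k)-\F(\Phi^{-1}Y,\mu^*)=\int\big(f(\cdot-x)-f(\cdot-z)\big)d\rho^*\le C+\sum_{j\ne i}f(x_j-x).$$
The map $\Phi$ is bi-Lipschitz and fixes $x$. So the last sum is at most $C\sum_j\log_+(C/|y_j-x|)$, whose $\pi'_Y$-integral is bounded. It is therefore tight, and Proposition \ref{first} is proven. \qed

\subsection{Estimating the mixed second variation}
We prove Proposition \ref{second}. Fix $X\in\G_k$, let $\rho,E,e_B$ now be attached to $(X,\mu_k)$, and write $\pi=\pi_X$. We consider two moves $\alpha=(i,z)$ and $\tilde\alpha=(\tilde\imath,\tilde z)$, and put a tilde on all objects attached to the second. By \eqref{spread},
\begin{equation}\label{avg}
\sup_y\int\omega(y)^2d\pi(\alpha)\lesssim\RN:=N^{-1}\log^2N .
\end{equation}
Call the pair of moves {\it separated} if $\dist(\{z,x\},\{\tilde z,\tilde x\})>1$. The other pairs have $\pi\otimes\pi$-measure $O(\RN)$.

Let $Y=\T_k(X,\tilde\alpha)$. For a separated pair, $\alpha':=(i,\tilde\Phi(z))$ is a move for $Y$. The main estimate is
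\begin{equation}\label{main}
\iint_{\rm separated}\big|\log W_{k+1}(Y,\alpha')-\log W_k(X,\alpha)\big|\,d\pi\,d\pi\lesssim N\RN^2\log N=\frac{\log^5N}N .
\end{equation}

\smallskip
{\bf Step 1} (Interpolation). For $s,t\in[0,1]$, let $\psi^s,\Phi^s_t,r^s_t$ be the objects of Lemma \ref{transport} with parameters $(k+s,\tilde\Phi_s(z),\tilde\Phi_s(x))$. Define
$$\Psi:=\Phi_t^s\circ\tilde\Phi_s,\qquad
\mathfrak a:=\sum_j\delta_{x_j}+t(\delta_z-\delta_x)+s(\delta_{\tilde z}-\delta_{\tilde x}),\qquad
\hat\mu:=\Psi^{-1}\#\mu_{k+s+t},$$
and, with $\hat\rho:=\mathfrak a-\hat\mu$,
$$\Xi(s,t):=\frac12\iint_{y\ne y'}\g\big(\Psi(y)-\Psi(y')\big)\,d\hat\rho(y)\,d\hat\rho(y').$$
At $(s,t)=(0,0),(0,1),(1,0),(1,1)$, this is the energy $\F$ of $X$, $\T_k(X,\alpha)$, $Y$ and $\T_{k+1}(Y,\alpha')$ respectively, each with its background $\mu_{k+s+t}$. The difference in \eqref{main} thus equals
\begin{equation}\label{mixed}
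\int_0^1\!\!\int_0^1\partial_s\partial_t\Big(-\beta\,\Xi+\sum_{j\ne i,\tilde\imath}\log\det D\Psi(x_j)\Big)ds\,dt+O\big(\omega(\tilde z)^2+\omega(\tilde x)^2\big).
\end{equation}
The last term is the Jacobian factor of the particle $\tilde\imath$, and its integral is $O(\RN)$.

Applying \eqref{pull} twice, together with \eqref{piola} and $\dive S=\delta_0-\eta$, we get $\hat\rho=\dive\hat E$ with
\begin{align}\label{Ehat}
\hat E={}&E+s\big(S(\cdot-\tilde z)-S(\cdot-\tilde x)\big)-\tilde r_s\\
&+\adj(D\tilde\Phi_s)\Big(tS\big(\tilde\Phi_s-\tilde\Phi_s(z)\big)-tS\big(\tilde\Phi_s-\tilde\Phi_s(x)\big)-r^s_t\circ\tilde\Phi_s\Big).\notag
\end{align}
Outside $L\Sigma$ we have $\Psi=\id$, $\hat\rho=\rho$ and $\hat E=E$.

\smallskip
{\bf Step 2} (An algebra of functions). Let $u(s,t;\alpha,\tilde\alpha)$ take its values in a normed space. Call $u$ {\it regular} if $\|u\|\lesssim1$ and, for all $s,t$,
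$$\|\partial_tu\|\le A(\alpha),\qquad\|\partial_su\|\le A'(\alpha,\tilde\alpha),\qquad\|\partial_s\partial_tu\|\le A''(\alpha,\tilde\alpha),$$
where
$$\int A\,d\pi\lesssim\RN,\qquad\sup_\alpha\int A'\,d\pi(\tilde\alpha)\lesssim\RN,\qquad\iint A''\,d\pi\,d\pi\lesssim\RN^2 .$$
Note that $\iint AA'\,d\pi\,d\pi\lesssim\RN^2$. By the Leibniz and chain rules, regularity is therefore preserved by bounded bilinear maps and by composition with functions bounded in $C^2$. It is also preserved by sums and by averages. All the regularity statements below are uniform in the squares $B,B'$.

Let $P$ be a symbol of order at least $2$. Evaluated at $(y,\tilde z,\tilde x,k,s)$, it is regular in $L^\infty(B)$ by \eqref{avg}. We claim that the same is true of
$$u(y):=P\text{ evaluated at }\big(\tilde\Phi_s(y),\tilde\Phi_s(z),\tilde\Phi_s(x),k+s,t\big).$$
Since $\tilde\Phi_s$ is bi-Lipschitz, $|u|+|\partial_tu|\lesssim\omega(y)^2$. Put $\tilde\varpi(y,y'):=\int_0^1\tilde\omega(y+\tau(y'-y))^2d\tau$. Then
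\begin{equation}\label{relative}
\big|\partial_s\big(\tilde\Phi_s(y)-\tilde\Phi_s(z)\big)\big|=|\tilde\psi(y)-\tilde\psi(z)|\lesssim|y-z|\,\tilde\varpi(y,z),
\end{equation}
and likewise for $x$. The slow variables $\mathsf s$ move at speed $|\tilde\psi|/L$ or $1/N$, and both are $O(\tilde\omega^2)$ on $L\Sigma$. So \eqref{symbol} gives
$$|\partial_su|+|\partial_s\partial_tu|\lesssim\omega(y)^2\Big(\tilde\varpi(y,z)+\tilde\varpi(y,x)+\tilde\omega(y)^2+\tilde\omega(z)^2+\tilde\omega(x)^2\Big).$$
For fixed $y$ and $\alpha$, the bracket has $\pi(d\tilde\alpha)$-integral $O(\RN)$ by \eqref{avg}. This proves the claim.

We deduce four facts.
\begin{enumerate}
\item $D\Psi=(I+tD\psi^s\circ\tilde\Phi_s)(I+sD\tilde\psi)$ and $(\Psi-\id)/L$ are regular in $L^\infty(B)$, and $|D\Psi-I|\le\frac9{16}$.
\item Hence $\log\det D\Psi$ and $\hat\mu=\mu_{k+s+t}(\Psi)\det D\Psi$ are regular in $L^\infty(B)$.
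\item $\mathfrak a$ is $e_B$ times a regular function with values in the measures on $B$, by \eqref{spread}.
\item $\hat E$ is $e_B$ times a regular function with values in $L^1(B)$. For the terms of \eqref{Ehat} containing $r$ this is the claim. For those containing $S$ it follows from \eqref{relative}, because $S$ has compact support and $|S(y)|+|y||DS(y)|\lesssim1/|y|$.
\end{enumerate}
By (2), the Jacobian terms in \eqref{mixed} contribute $O(N\RN^2)$ to \eqref{main}.

\smallskip
{\bf Step 3} (The energy). We have $\Psi(y)-\Psi(y')=\mathsf A(y-y')$ with $\mathsf A:=\int_0^1D\Psi(y'+\tau(y-y'))\,d\tau$. The matrix $\mathsf A$ is regular in $L^\infty(B\times B')$ and $|\mathsf A-I|\le\frac9{16}$. Let $\vartheta$ be a smooth even cutoff, equal to $1$ near $0$ and supported in the unit disc. We split $\Xi=\Xi_{\rm far}+\Xi_{\rm near}$ by inserting the factors $1-\vartheta(y-y')$ and $\vartheta(y-y')$.

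Integrating by parts in both variables,
$$\Xi_{\rm far}=\frac12\iint\nabla_y\nabla_{y'}\Big[(1-\vartheta(y-y'))\,\g(\Psi(y)-\Psi(y'))\Big]:\hat E(y)\otimes\hat E(y')\,dy\,dy' .$$
By homogeneity of $\nabla\g$ and $D^2\g$, this kernel is $\jb{y-y'}^{-2}$ times a function of $(\mathsf A,D\Psi(y),D\Psi(y'))$ which is bounded in $C^2$ uniformly in $y,y'$. So the contribution of $B\times B'$ is $e_Be_{B'}\jb{B-B'}^{-2}$ times a regular function. It does not depend on $(s,t)$ unless $B$ or $B'$ meets $L\Sigma$. By Lemma \ref{energy},
$$\sum_{B\cap L\Sigma\ne\emptyset}\ \sum_{B'}\frac{e_Be_{B'}}{\jb{B-B'}^2}\lesssim N\log N,$$
using Young's inequality for $|B-B'|\le L$ and Cauchy--Schwarz for $|B-B'|>L$. Thus $\Xi_{\rm far}$ contributes $O(N\RN^2\log N)$ to \eqref{main}.

In $\Xi_{\rm near}$, write
$$\g(\Psi(y)-\Psi(y'))=\g(y-y')-\log\Big|\mathsf A\,\frac{y-y'}{|y-y'|}\Big| .$$
The second term is regular in the supremum norm off the diagonal, so it can be paired with the measures $\hat\rho\otimes\hat\rho$. The first is locally integrable and independent of $(s,t)$, so it can be paired with $\mathfrak a\otimes\hat\mu$ and $\hat\mu\otimes\hat\mu$. By (2) and (3), these terms contribute $O(\RN^2\sum_Be_B^2)=O(N\RN^2)$. There remains the pairing of $\vartheta\g$ with $\mathfrak a\otimes\mathfrak a$. Its mixed derivative only involves one point of $\{z,x\}$ together with one of $\{\tilde z,\tilde x\}$, and so vanishes for separated pairs. This proves \eqref{main}.

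\smallskip
{\bf Step 4} (Conclusion). In the integral defining $\W_{k+1}(Y)$, keep only the moves $\alpha'$ which come from separated pairs, and change variables. This gives
$$\W_{k+1}(Y)\ge\int_{\rm separated}\varphi(\alpha')\,\gamma_i(Y)\min\big(W_{k+1}(Y,\alpha'),M\big)\det D\tilde\Phi(z)\,d\pi(\alpha).$$
We compare the integrand with that of $\W_k(X)$ factor by factor. First,
$$|\varphi(\alpha')-\varphi(\alpha)|+|\det D\tilde\Phi(z)-1|\lesssim\tilde\omega(z)^2+\tilde\omega(x)^2 .$$
Next, as in \eqref{relative},
$$|\gamma_i(Y)-\gamma_i(X)|\lesssim\tilde\omega(x)^2+\frac1{\log N}\sum_j\jb{x_j-x}^{-3}\,\tilde\varpi(x_j,x).$$
Since $\gamma_i(X)>0$, we have $\sum_j\jb{x_j-x}^{-3}<\log N$. So both right-hand sides have $\pi(d\tilde\alpha)$-integral $O(\RN)$. Finally, $u\mapsto\min(e^u,M)$ is $M$-Lipschitz, so \eqref{main} controls the remaining factor. The pairs which are not separated contribute $O(M\RN)$. Proposition \ref{second} follows. \qed

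\end{document}
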